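\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\z}{\mathbb Z}
\newcommand{\q}{\mathbb Q}
\newcommand{\f}{\mathbb F}
\newcommand{\cp}{\mathbb C\mathrm P}
\newcommand{\m}{\mathrm{MCG}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Sym}{Sym}

\title[Symmetries and Hilbert's tenth problem]{Symmetries of simply-connected manifolds and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether a closed simply-connected smooth manifold admits a non-trivial diffeomorphism of finite order, or whether it admits a circle action. We also prove that the Nielsen realization problem for these manifolds is undecidable, already for subgroups of order two of the mapping class group. The results hold in each dimension $n\ge 22$ with $n\equiv 2 \pmod 4$. To a Diophantine equation we attach a $\cp^2$-bundle which carries a circle action if the equation has an integral solution, and has no finite symmetry at all otherwise.
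\end{abstract}

\maketitle

\section{Introduction}

The finite symmetries of a closed surface are governed by its mapping class group: by Kerckhoff's theorem \cite{Ker} every finite subgroup of it is realized by a group of diffeomorphisms. Kreck and Su \cite{KS} computed the mapping class groups of simply-connected $6$-manifolds resembling complete intersections, and found that many algebraic features of the surface case survive. In fact simply-connected manifolds of dimension at least $6$ are well behaved in general. Their mapping class groups are commensurable, up to finite kernel, to arithmetic groups \cite{Sul}, and an algorithm decides whether two of them are diffeomorphic \cite{NW}. So one may hope to determine their symmetries too.

There are two basic questions. Which of these manifolds admit an action of a finite group, or of the circle? And which finite groups of mapping classes come from actions? The first question lies behind the problem of Raymond and Schultz on manifolds without symmetry \cite[p.~260]{BH}, and the second is the Nielsen realization problem. Many obstructions are known, coming from characteristic numbers, from Smith theory and from the cohomology ring.

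In this paper we show that neither question has an algorithmic answer. In particular no computable list of obstructions can be complete. The reason is that the existence of a periodic diffeomorphism can be equivalent to the solvability of an arbitrary polynomial equation in integers.

It is easy to produce a circle action from a solution. The work lies in the converse, where we must extract an integral solution from an arbitrary periodic diffeomorphism. We find it in the homology class of a component of the fixed point set.

\section{Results}

\subsection{The setting}
Manifolds and group actions are smooth, and manifolds are oriented. Diffeomorphisms are allowed to reverse the orientation. We write $\m(M)$ for the group of isotopy classes of orientation preserving diffeomorphisms of $M$.

\begin{defn}
A closed connected manifold is {\bf symmetric} if it has a diffeomorphism of finite order other than the identity. Otherwise it is {\bf asymmetric}.
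\end{defn}

Equivalently, $M$ is symmetric if some Riemannian metric on $M$ has a non-trivial isometry. A set $A\subset\mathbb N$ is {\bf recursively enumerable} if some algorithm lists its elements. There are such sets for which no algorithm decides membership.

\subsection{Existence of symmetries}

\begin{thm}\label{thm:main}
Let $n\ge 22$, $n\equiv 2\pmod 4$, and let $A\subset \mathbb N$ be recursively enumerable. There are compact $n$-manifolds $M_+$ and $M_-$ with common boundary $Y$, and a diffeomorphism $\psi$ of $Y$, such that the closed manifolds
$$M_a=M_+\cup_{\psi^a}M_-\qquad (a\in\mathbb N)$$
are simply-connected and have the following properties.
\begin{enumerate}
\item If $a\in A$, then $M_a$ admits an effective circle action.
\item If $a\notin A$, then $M_a$ is asymmetric.
\end{enumerate}
All the $M_a$ are $\cp^2$-bundles over one and the same manifold.
\end{thm}

The manifold $M_a$ is assembled from $M_+$, $M_-$ and $a$ copies of the mapping cylinder of $\psi$. These three pieces are described once and for all, so a finite description of $M_a$, say an atlas with computable transition maps, can be computed from $a$. Taking $A$ undecidable we obtain

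\begin{cor}\label{cor:undec}
Fix $n$ as above and an integer $d\ge2$. None of the following properties of a closed simply-connected $n$-manifold $M$ can be decided by an algorithm:
\begin{enumerate}
\item $M$ is symmetric;
\item $M$ admits an effective action of $\z/d$;
\item $M$ admits an effective circle action;
\item the identity component of $\mathrm{Diff}(M)$ contains a non-trivial element of finite order.
\end{enumerate}
Moreover, no algorithm lists the descriptions of the asymmetric simply-connected $n$-manifolds.
\end{cor}

Simply-connected manifolds with little symmetry were first found by Puppe \cite{Pu95,Pu07}, who constructed $6$-manifolds without orientation preserving finite actions. Olbermann \cite{Olb} showed that these have orientation reversing involutions. Kreck \cite{Kr09} obtained non-smoothable $6$-manifolds without finite actions admitting equivariant tubular neighborhoods. Part (2) of Theorem \ref{thm:main} provides asymmetric manifolds, but the point of the theorem is that these cannot be told apart from the symmetric ones.

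\subsection{The Nielsen realization problem}
Kerckhoff's theorem is known to fail in higher dimensions, for example for some nilmanifolds \cite{RS} and for the K3 surface \cite{BK,FL}. One can still ask for a criterion. The next theorem shows that there is no computable one.

\begin{thm}\label{thm:nielsen}
In the situation of Theorem \ref{thm:main} let $X_a=M_a\#(S^{n/2}\times S^{n/2})$. There is a diffeomorphism $\varphi_a$ of $X_a$, computable from $a$, whose class has order two in $\m(X_a)$, and which is isotopic to an involution if and only if $a\in A$.
\end{thm}

\begin{rem}
Hilbert's tenth problem has been used before in simply-connected topology, for extensions of maps \cite{CKMVW} and for smooth embeddings \cite{MW}. We know of no earlier result of this kind for group actions. We do not claim that the dimension $22$ is optimal. Our proof uses smoothness, and it uses $n\equiv2\pmod 4$ in order to take the signature of a fixed submanifold of codimension two.
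\end{rem}

\noindent\textbf{Outline of the paper.}
Section \ref{sec:pre} collects the results we quote. In Section \ref{sec:constr} we construct a manifold $B$ and complex $3$-plane bundles $\xi$ over it, and put $M_a=\mathbb P(\xi)$. The given Diophantine problem becomes the equation $e^3=-c_3(\xi)$ for a class $e\in H^2(B;\z)$. A solution splits a line bundle off $\xi$, which yields a circle action.

The converse takes three steps. In Section \ref{sec:coh} we show that a periodic diffeomorphism acts trivially on $H^2$. In Section \ref{sec:var} we show that certain classes from the base have weight zero at every fixed point. For this we study how the relations of the cohomology ring change in the Borel construction. This is Puppe's method of deformations of negative weight \cite{Pu95}, applied to a ring for which the calculation can be done by hand for all primes at once.

In Section \ref{sec:fix} we deduce that the fixed point set has components of codimension $2$ and $4$ which intersect the fibres non-trivially. As they are disjoint, they factor the Chern polynomial of $\xi$, and so give a rational solution. Finally we show that the solution is integral, since a denominator would make the signature of the fixed point set too large for Smith theory. Bounding Betti numbers of codimension two submanifolds by signatures is a classical idea, see \cite{TW}. The theorems are proved in Section \ref{sec:proofs}.

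\section{Preliminaries}\label{sec:pre}

\subsection{Cubic equations}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}, for each recursively enumerable set $A$ there is an integral polynomial $P$ such that $a\in A$ if and only if $P(a,-)$ has an integral zero. We use the following form of it.

\begin{lem}\label{lem:cubic}
There are integral cubic forms $\Phi_0,\dots,\Phi_J$ in variables $z_0,\dots,z_m$, with $\Phi_0=z_0^3$, such that for all $a\in\mathbb N$ and all $\Lambda\in \z$ the system
\begin{equation}\label{eq:system}
\Phi_0=1,\qquad \Phi_1=a,\qquad \Phi_2=\Lambda,\qquad \Phi_j=0\quad(j\ge3)
\end{equation}
has an integral solution if and only if $a\in A$.
\end{lem}
\begin{proof}
Introduce a variable for each intermediate result in the evaluation of $P$. This turns $P=0$ into a system of equations of degree at most two in variables $z_1,\dots,z_{m-1}$, where $z_1$ stands for $a$. Homogenize these to degree three with $z_0$, and call the results $\Phi_3,\dots,\Phi_J$. Put $\Phi_1=z_0^2z_1$ and $\Phi_2=z_0^2z_m$.
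\end{proof}

The constant $\Lambda$ has no influence on solvability. It will later be chosen large.

\subsection{Representing homology classes}\label{sec:surgery}
Let $K$ be a simply-connected finite complex with a stable vector bundle $\nu$. A normal map is a map $B\to K$ from a closed manifold, covered by a bundle map from its stable normal bundle to $\nu$. By the Pontrjagin--Thom construction and Serre's finiteness theorem, the classes in $H_{2r}(K;\z)$ represented by normal maps form a subgroup of finite index. By surgery below the middle dimension \cite[Theorem 1.2]{Wall}, each of them is represented by an $r$-connected normal map.

\subsection{Fixed point sets}
Let $G=\z/p$, $p$ a prime, act on a closed $n$-manifold $X$. We write $H^*_G$ for Borel cohomology, $t$ for a generator of $H^2(BG;\z)$, and $\int_X$ for evaluation on the fundamental class. The letter $F$ denotes a component of the fixed point set. The Smith inequality \cite[Chapter III]{Br} says that
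\begin{equation}\label{eq:smith}
\sum_F\dim H^*(F;\f_p)\le \dim H^*(X;\f_p).
\end{equation}

Suppose that $G$ preserves the orientation and that all $F$ are oriented. The equivariant Euler class $e_G(F)$ of the normal bundle of $F$ is invertible in $H_G^*(F;\f_p)[t^{-1}]$. For $z\in H^n_G(X;\f_p)$ we have
\begin{equation}\label{eq:loc}
\int_X z=\sum_F\int_F\frac{z|_F}{e_G(F)} .
\end{equation}
Indeed, $z$ and the sum of the push-forwards of the classes $z|_F/e_G(F)$ have the same restriction to the fixed point set. So they agree after inverting $t$, by the localization theorem \cite[III.3]{tD}.

Finally, the signature of an oriented submanifold $F\subset X$ of codimension two, dual to $f\in H^2(X;\z)$, is given by Hirzebruch's formula \cite[\S9]{Hi}
\begin{equation}\label{eq:index}
\sign(F)=\int_X\tanh(f)\,L(X).
\end{equation}

\section{The manifolds $M_a$}\label{sec:constr}

\noindent\emph{Convention.} We fix $A$, the forms $\Phi_j$, and $n=2r+4$. Thus $r$ is odd and $r\ge9$.

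\subsection{A blow-up of a product of lines}
Let $\Gamma$ be a finite graph without loops or multiple edges. Take a product of copies of $\cp^1$, one for each vertex $i$. In the $i$-th copy choose distinct points $P_{i\alpha}$, one for each edge $\alpha$ at $i$. For an edge $\alpha=ij$, consider the subvariety of codimension two on which the $i$-th and $j$-th coordinates equal $P_{i\alpha}$ and $P_{j\alpha}$. Adjacent edges give disjoint subvarieties, and disjoint edges involve different coordinates. Let $Z_\Gamma$ be obtained by blowing up all these subvarieties in turn.

Let $h_i\in H^2(Z_\Gamma;\z)$ be the pull-back of the generator from the $i$-th factor, and let $y_\alpha$ be the class of the exceptional divisor of $\alpha$. A product of these generators is {\bf admissible} if the vertices and edges indexing its factors are pairwise disjoint.

\begin{lem}\label{lem:Z}
The admissible monomials form a basis of $H^*(Z_\Gamma;\z)$. For distinct edges $\alpha=ij$ and $\beta=ik$ we have
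\begin{equation}\label{eq:rel}
h_i^2=0,\qquad h_iy_\alpha=0,\qquad y_\alpha y_\beta=0,\qquad y_\alpha^2+h_ih_j=0 .
\end{equation}
\end{lem}
\begin{proof}
The third relation holds because the divisors are disjoint. The others are pulled back from the blow-up of $\cp^1\times\cp^1$ in the point $(P_{i\alpha},P_{j\alpha})$.

Let $\Gamma'$ be $\Gamma$ without the edge $\alpha$, and let $\Gamma''$ be $\Gamma$ without the vertices $i,j$ and all edges at them. Then $Z_\Gamma$ is the blow-up of $Z_{\Gamma'}$ along a copy of $Z_{\Gamma''}$. Hence $H^*(Z_\Gamma)=H^*(Z_{\Gamma'})\oplus y_\alpha H^*(Z_{\Gamma''})$, and the first claim follows by induction.
\end{proof}

From now on $\Gamma$ is the complete bipartite graph on two sets of $\ell$ vertices, where $\ell\ge r$ is so large that
\begin{equation}\label{eq:ell}
\binom{2\ell}{r-1}\ge 2\ell+\ell^2+m+1 .
\end{equation}
Put $Z=Z_\Gamma$ and $V=H^2(Z;\q)$. Let $1,\dots,r$ be vertices on the same side of $\Gamma$, and put
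$$\mu=h_1h_2\cdots h_r .$$
Fixing all other coordinates at general values gives a submanifold $(\cp^1)^r\subset Z$ which misses the exceptional divisors. Its fundamental class takes the value $1$ on $\mu$ and $0$ on all other admissible monomials.

\subsection{A complex encoding the equations}
Let $T=(\cp^\infty)^{m+1}$, with its standard cells and with generators $x_0,\dots,x_m\in H^2(T;\z)$. For each $j$ there is a class $\phi_j\in H_6(T;\z)$ with
$$\langle (z_0x_0+\dots+z_mx_m)^3,\phi_j\rangle=6\,\Phi_j(z).$$
Its value on a monomial $x^I$ is $I!$ times the coefficient of $z^I$ in $\Phi_j$. By the Hurewicz theorem $H_6(T)\cong\pi_6(T,T^{(4)})$. So we can attach $6$-cells $\varepsilon_0,\dots,\varepsilon_J$ to the $4$-skeleton $T^{(4)}$ to obtain a complex $C$, with a map $C\to T$ sending $[\varepsilon_j]$ to $\phi_j$. Put $U=H^2(C;\q)$. The group $H^4(C;\z)$ has the monomials $x_ix_j$ as a basis.

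Recall that $\pi_5(U(3))\cong\z$, and that a generator is the clutching function of a bundle over $S^6$ with $c_3=\pm2$. Let $g\colon S^5\to U(3)$ be a smooth map representing the generator with $c_3=-2$. Denote the right hand sides in \eqref{eq:system} by $b_0,\dots,b_J$. Starting with the trivial complex $3$-plane bundle over $C$, cut out a small disk in each cell $\varepsilon_j$ and glue the bundle back by $g^{3b_j}$. The result $\xi$ has $c_1(\xi)=c_2(\xi)=0$, and
$$c:=-c_3(\xi)\quad\text{satisfies}\quad \langle c,[\varepsilon_j]\rangle=6b_j .$$
Consequently, for rational $z_0,\dots,z_m$,
\begin{equation}\label{eq:root}
(z_0x_0+\dots+z_mx_m)^3=c\quad\Longleftrightarrow\quad z \text{ solves \eqref{eq:system}}.
\end{equation}

\subsection{The base}
Let
$$K=Z\times C\times S^7_1\times S^7_2\times S^7_3\times S^{2r-6},$$
and let $s\in H^{2r-6}(K;\z)$ be the generator coming from the last factor. Since $2r-6$ is divisible by $4$, this sphere carries a stable bundle with non-zero Pontrjagin class. Let $\nu$ be its pull-back to $K$. By \S\ref{sec:surgery} there is an $N\ge2$ such that all classes in $N\cdot H_{2r}(K;\z)$ are represented by normal maps. We choose homology classes of $Z$ as follows.
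\begin{enumerate}
\item[(a)] The class $\beta\in H_{2r}(Z)$ takes the value $1$ on $\mu$, and pairwise distinct positive multiples of $N$ on the other admissible monomials of length $r$.
\item[(b)] The classes $\beta_0,\dots,\beta_m\in N\cdot H_{2r-2}(Z)$ are linearly independent over $\q$ modulo the subspace $\{v\cap\beta\mid v\in V\}$. This is possible by \eqref{eq:ell}.
\item[(c)] The classes $\gamma_{12},\gamma_{13},\gamma_{23}\in N\cdot H_{2r-14}(Z)$ are linearly independent.
\end{enumerate}
Let $S^2_j\subset C$ be the sphere dual to $x_j$. The class
\begin{equation}\label{eq:kappa}
\beta+\sum_j\beta_j\times[S^2_j]+\sum_{i<j}\gamma_{ij}\times[S^7_i\times S^7_j]+N[\varepsilon_2]\times[S^{2r-6}]
\end{equation}
is congruent modulo $N$ to the class of the stably parallelizable manifold $(\cp^1)^r\subset Z$, over which $\nu$ is trivial. Hence it is represented by an $r$-connected normal map $B\to K$. The manifold $B$ is simply-connected, and $H^i(K)\cong H^i(B)$ for $i\le8$. We use the same names for classes on $K$ and their pull-backs. Then
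$$\int_B\mu=1,\qquad p(B)=1+\lambda's,\qquad L(B)=1+\lambda s$$
with non-zero rational numbers $\lambda'$ and $\lambda$.

It is important that $B$ depends neither on $a$ nor on $\Lambda$. Let $b$ be the number of cells in some CW structure on $B$. We now fix a positive integer $\Lambda$ with
\begin{equation}\label{eq:Lambda}
|\lambda|\,\Lambda>3b+2 .
\end{equation}
By \eqref{eq:kappa} we have $\int_B s\,c=6N\Lambda$.

\subsection{The projective bundles}\label{sec:M}
Let $M=M_a$ be the bundle of lines in the pull-back of $\xi$ to $B$. It is a closed simply-connected $n$-manifold.

Make the map $B\to C$ transverse to the boundary of the small disk in $\varepsilon_1$, and let $M_+$ and $M_-$ be the parts of $M$ lying over this disk and over its complement. They do not depend on $a$. They are glued by $\psi^a$, where $\psi$ is the fibrewise diffeomorphism given by $g^3$. So $M_a$ has the form stated in Theorem \ref{thm:main}.

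Let $u\in H^2(M;\z)$ be the first Chern class of the dual of the tautological line bundle. Then
$$H^*(M)=H^*(B)[u]/(u^3-c).$$
Integration along the fibre sends $1,u,u^2,u^3,u^4,u^5$ to $0,0,1,0,0,c$. The tangent bundle along the fibres is a complex $2$-plane bundle with total Chern class $(1+u)^3-c=1+3u+3u^2$. Therefore
\begin{equation}\label{eq:pont}
\begin{aligned}
p(M)&=(1+\lambda's)(1+3u^2+9u^4),\\
L(M)&=(1+\lambda s)\bigl(1+u^2+\tfrac65u^4+\cdots\bigr).
\end{aligned}
\end{equation}

\begin{prop}\label{prop:circle}
If $a\in A$, then $M_a$ admits a semi-free circle action with a fixed component of codimension two.
\end{prop}
\begin{proof}
By \eqref{eq:root} there is a class $e\in H^2(C;\z)$ with $e^3=c$. Let $E$ be the line bundle with $c_1(E)=e$. Then $c_3(\xi\otimes E)=e^3-c=0$. As $C$ is $6$-dimensional, this class is the only obstruction to a nowhere zero section of $\xi\otimes E$. So $\xi\cong E^{-1}\oplus\xi'$, and the pull-back of this splitting to $B$ can be taken smooth. Let the circle act by scalars on $E^{-1}$ and trivially on $\xi'$. The induced action on $M$ is semi-free, with fixed components $\mathbb P(\xi')$ and $\mathbb P(E^{-1})$.
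\end{proof}

We record the low dimensional cohomology of $M$. It vanishes in degrees $1$, $3$ and $5$. The group $H^2(M;\z)$ is free with basis $h_i,y_\alpha,x_j,u$. The group $H^4(M;\z)$ is free too. A basis consists of the admissible monomials of length two, together with all products of two basis elements of which at least one is $u$ or some $x_j$.

The following facts hold over any field. They are immediate from this description and \eqref{eq:rel}. Here $\Ann$ denotes the annihilator in $H^2(M)$.

\begin{lem}\label{lem:mult}
Multiplication by $h_i$ or by $y_\alpha$ maps each basis element of $H^2(M)$ either to zero or, up to sign, to a basis element of $H^4(M)$, and no basis element of $H^4(M)$ is hit twice. Moreover:
\begin{enumerate}
\item $\Ann(h_i)$ is spanned by $h_i$ and the $y_\alpha$ with $\alpha$ an edge at $i$;
\item for $\alpha=ij$, $\Ann(y_\alpha)$ is spanned by $h_i$, $h_j$ and the $y_\beta$ with $\beta\ne\alpha$ adjacent to $\alpha$;
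\item if $\alpha\neq\beta$ are adjacent, no basis element occurs both in $y_\alpha H^2(M)$ and in $y_\beta H^2(M)$.
\end{enumerate}
\end{lem}

\section{The action on cohomology}\label{sec:coh}

\begin{prop}\label{prop:trivial}
A diffeomorphism of $M$ of finite order preserves the orientation and acts trivially on $H^2(M;\z)$.
\end{prop}

\begin{proof}
We use rational coefficients and write $\tau$ for the induced automorphism. We have $H^2(M)=V\oplus U\oplus\q u$.

\smallskip
\emph{Step 1: $\tau u=\delta u$ with $\delta=\pm1$.}
By \eqref{eq:pont} we have $p_1(M)=3u^2$, so $(\tau u)^2=u^2$. Writing $\tau u=\delta u+x$ with $x\in H^2(B)$, and comparing the coefficients of $u^2$ and $u$, we get $\delta^2=1$ and $x=0$.

\smallskip
\emph{Step 2: $\tau$ permutes the classes $\pm h_i$ and the classes $\pm y_\alpha$.}
A class of square zero lies in $V$, since $\Sym^2(U\oplus\q u)$ is a summand of $H^4(M)$. Let $v=\sum a_ih_i+\sum a_\alpha y_\alpha$ be non-zero with $v^2=0$. Then
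$$2a_ia_j=a_{ij}^2\quad(i\ne j),\qquad a_ka_\alpha=0\quad(k\notin\alpha),$$
where $a_{ij}=0$ if $ij$ is not an edge. So either $v$ is a multiple of some $h_i$, or $v=a_ih_i+a_jh_j+a_{ij}y_{ij}$ with all three coefficients non-zero.

In the first case $\Ann(v)$ has dimension $\ell+1>3$. In the second case it lies in the span of $h_i,h_j,y_{ij}$. Indeed, any other basis element has non-zero product with $h_i$ or with $h_j$, and this monomial cannot cancel. Hence $\tau$ permutes the lines $\q h_i$. For $i\ne j$ the space $\Ann(h_i)\cap\Ann(h_j)$ is $\q y_{ij}$ if $ij$ is an edge, and zero otherwise. So $\tau$ permutes the lines $\q y_\alpha$ as well. The claim follows because $\tau$ preserves the integral lattice.

\smallskip
\emph{Step 3: $\tau|_V$ is a scalar $\epsilon=\pm1$, and $\deg\tau=\epsilon^r$.}
For $\sigma\in\Sym^rV$ we have $\int_M\sigma u^2=\langle\sigma,\beta\rangle$, hence
$$\langle\tau\sigma,\beta\rangle=\deg\tau\cdot\langle\sigma,\beta\rangle .$$
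If $\sigma$ is an admissible monomial, then $\tau\sigma$ is, up to sign, a product of distinct generators. In $H^*(Z)$ such a product is zero or admissible. Condition (a) therefore gives $\tau\sigma=\deg\tau\cdot\sigma$.

Given two distinct generators $v$ and $v'$ of $V$, choose a monomial $\sigma'$ of length $r-1$ such that $v\sigma'$ and $v'\sigma'$ are admissible. Both are multiplied by $\deg\tau$. It follows that $\tau$ fixes $v$ and $v'$ up to the same sign.

\smallskip
\emph{Step 4: $\epsilon=1$.}
The space $W=H^7(M)$ is $3$-dimensional and comes from the three $7$-spheres. Consider the pairing
$$\Lambda^2W\otimes\Sym^{r-7}V\to\q,\qquad (w\wedge w')\otimes\sigma\mapsto\int_Mww'\sigma u^2 .$$
By \eqref{eq:kappa} and condition (c), no non-zero element of $\Lambda^2W$ pairs trivially with all $\sigma$. Now $\tau$ multiplies $\sigma u^2$ by $\epsilon^{r-7}$ and has degree $\epsilon^r$. So it acts on $\Lambda^2W$ as the scalar $\epsilon$. Taking determinants gives $\epsilon^3=\det(\tau|_W)^2>0$. Thus $\epsilon=1$ and $\deg\tau=1$.

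\smallskip
\emph{Step 5: conclusion.}
By \eqref{eq:pont} the Pontrjagin class of $M$ in degree $2r-6$ is $\lambda's$, so $\tau s=s$. Since $\int_Msu^5=6N\Lambda\neq0$, we get $\delta=1$.

Let $x\in U$, and write $\tau x-x=v+\sum a_jx_j+a'u$ with $v\in V$. For all $\sigma\in\Sym^{r-1}V$ we have
$$0=\int_M\sigma(\tau x-x)u^2=\Bigl\langle\sigma,\ v\cap\beta+\sum a_j\beta_j\Bigr\rangle .$$
By condition (b) all $a_j$ vanish. So $\tau$ is the identity on $V\oplus\q u$ and on the quotient of $H^2(M)$ by it. Having finite order, it is the identity on $H^2(M)$.
\end{proof}

\section{The second variation of the cup product}\label{sec:var}

\noindent\emph{Convention.} In this section and the next, either $X=M$ and $p$ is any prime, or $X=M\#(S^{n/2}\times S^{n/2})$ and $p=2$. The collapse map $X\to M$ respects Pontrjagin classes and is an isomorphism on cohomology, except in the odd degree $n/2\ge11$. We assume that $G=\z/p$ acts effectively on $X$, preserving the orientation and acting trivially on $H^2(X;\z)$.

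\subsection{The definition of the variation}
The group $H^4(X;\z)$ is spanned by products, so $G$ acts trivially on it. Consider the integral Serre spectral sequence of the Borel construction. In the rows $j\le5$ the term $E_2^{i,j}$ vanishes unless $i$ and $j$ are even, and for even $i>0$ it is $t^{i/2}H^j(X;\f_p)$. So no differential starts in these rows, and none ends in total degree at most $6$.

In particular each basis element $v$ of $H^2(X;\z)$ has a lift $\wt v\in H^2_G(X;\z)$, unique up to a multiple of $t$. We choose such lifts and extend them linearly. If $v,v'$ are basis elements with $vv'=0$, then
$$\wt v\,\wt v'\equiv t\cdot\wt{\theta(v,v')}\pmod{t^2}$$
for a unique class $\theta(v,v')\in H^2(X;\f_p)$. In the same way, for an edge $\alpha=ij$ the element $\wt y_\alpha^{\,2}+\wt h_i\wt h_j$ determines a class $\theta_\alpha\in H^2(X;\f_p)$.

We call these classes the {\bf second variation of the cup product}. The variation of the cup product in \cite{KS} is read off from a mapping torus and lies in a quotient of $H^3$. Here it vanishes, and $\theta$ is the next term.

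Linear identities between the relations give identities between these classes, by passing to $E_\infty^{2,4}=tH^4(X;\f_p)$. For instance, if $vv'=vv''=0$, then
\begin{equation}\label{eq:syz}
v''\,\theta(v,v')=v'\,\theta(v,v'').
\end{equation}
For distinct edges $\alpha=ij$ and $\beta=ik$, multiplying $\wt y_\alpha^{\,2}+\wt h_i\wt h_j$ by $\wt y_\beta$ and by $\wt h_i$ gives
\begin{align}
y_\beta\,\theta_\alpha&=y_\alpha\,\theta(y_\alpha,y_\beta)+h_j\,\theta(h_i,y_\beta),\label{eq:syz2}\\
h_i\,\theta_\alpha&=y_\alpha\,\theta(h_i,y_\alpha)+h_j\,\theta(h_i,h_i).\label{eq:syz3}
\end{align}

\subsection{The vanishing of the weights}

\begin{prop}\label{prop:square}
The lifts can be chosen such that $\wt h_i^{\,2}=0$ for all vertices $i$.
\end{prop}

\begin{proof}
Let $\alpha=ij$ be an edge. For every other edge $\beta$ at $i$, equation \eqref{eq:syz} reads
$$y_\beta\,\theta(h_i,y_\alpha)=y_\alpha\,\theta(h_i,y_\beta).$$
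Both sides vanish by Lemma \ref{lem:mult}(3). There are at least two such $\beta$, and $\Gamma$ has no triangles. So by Lemma \ref{lem:mult}(2) the common annihilator of these $y_\beta$ is spanned by $h_i$ and $y_\alpha$. Thus
$$\theta(h_i,y_\alpha)=a_{i\alpha}h_i+b_{i\alpha}y_\alpha .$$
Equation \eqref{eq:syz} also gives $h_j\theta(y_\alpha,h_i)=h_i\theta(y_\alpha,h_j)$, that is, $a_{i\alpha}=a_{j\alpha}$. Subtracting $a_{i\alpha}t$ from $\wt y_\alpha$, for every edge, we arrange that
$$\theta(h_i,y_\alpha)=b_{i\alpha}y_\alpha .$$

Next, $y_\alpha\theta(h_i,h_i)=h_i\theta(h_i,y_\alpha)=0$ for all edges $\alpha$ at $i$. By Lemma \ref{lem:mult}(2) this forces $\theta(h_i,h_i)=d_ih_i$ for some $d_i\in\f_p$.

We now compute the coefficient of $h_j$ in $\theta_\alpha$ in two ways. Compare the coefficients of $h_jy_\beta$ in \eqref{eq:syz2}. This monomial does not occur in the first term on the right, by Lemma \ref{lem:mult}(3), so the answer is $b_{i\beta}$. On the other hand, the right hand side of \eqref{eq:syz3} is $(d_i-b_{i\alpha})h_ih_j$, so the answer is $d_i-b_{i\alpha}$. Hence
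$$b_{i\alpha}+b_{i\beta}=d_i\qquad\text{for all distinct edges $\alpha,\beta$ at $i$.}$$
As there are at least three edges at $i$, all the $b_{i\alpha}$ have a common value $b_i$, and $d_i=2b_i$. After subtracting $b_it$ from $\wt h_i$ we have $\theta(h_i,y_\alpha)=0$ and $\theta(h_i,h_i)=0$.

So $\wt h_i^{\,2}=d\,t^2$ and $\wt h_i\wt y_\alpha=d'\,t^2$ with $d,d'\in\f_p$. Then $d\,t^2\wt y_\alpha=d'\,t^2\wt h_i$. In $E_\infty^{4,2}=t^2H^2(X;\f_p)$ this says $d\,y_\alpha=d'h_i$, so $d=0$.
\end{proof}

Let $F$ be a component of the fixed point set. Since $H^1(BG;\z)=0$, every lift restricts to $F\times BG$ in the form
\begin{equation}\label{eq:weight}
\wt v|_F=v|_F+\omega t\qquad(\omega\in\f_p).
\end{equation}
We call $\omega$ the {\bf weight} of $\wt v$ on $F$. Restricting $\wt h_i^{\,2}=0$ to a point of $F$ shows that $\wt h_i$ has weight zero. Putting $\wt\mu=\wt h_1\cdots\wt h_r$ we obtain

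\begin{cor}\label{cor:mu}
We have $\wt\mu|_F=\mu|_F$ for every $F$. In particular $\wt\mu|_F=0$ if $F$ has codimension greater than $4$.
\end{cor}

\section{Determination of the fixed point set}\label{sec:fix}

\subsection{Essential components}
Since $G$ preserves the orientation, every $F$ has even positive codimension. The following lemma is a variant of a result of Edmonds \cite{Ed}.

\begin{lem}
Every $F$ is orientable.
\end{lem}
\begin{proof}
For odd $p$ the normal bundle $\nu_F$ has a complex structure. Let $p=2$, and let $\zeta$ generate $H^1(BG;\f_2)$. The group $H^2_G(X;\f_2)$ is spanned by the reductions of $t$ and of the lifts $\wt v$. By \eqref{eq:weight}, the restriction of any of its elements to $F\times BG$ has no component in $H^1(F;\f_2)\cdot\zeta$.

Apply this to the equivariant class $w_2(TX)$. Over $F\times BG$ the tangent bundle is the sum of $TF$ and of $\nu_F$ twisted by the sign representation. As $\nu_F$ has even rank, the component in question is $w_1(\nu_F)\zeta$. So $w_1(\nu_F)=0$.
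\end{proof}

We orient each $F$ and write $[F]\in H^*(X;\z)$ for the dual class. If $F$ has codimension $2$ or $4$, let $k_F\in\z$ be the coefficient of $u$ or $u^2$ in $[F]$, respectively. We call such a component {\bf essential} if $k_F\not\equiv0\pmod p$.

We need two simple observations. First, by \eqref{eq:root} and the equation $z_0^3=1$ we have $c\ne0$, and:
\begin{equation}\label{eq:inU}
\parbox{0.8\textwidth}{if $e\in H^2(B;\q)$ and $e^3=c$, then $e\in U$, and the coefficient of $x_0$ in $e$ is $1$.}
\end{equation}
Indeed, write $e=e_V+e_U$. The K\"unneth components of $e^3=c$ in $H^6(B)=H^6(K)$ give $e_U^3=c$ and $e_V\otimes e_U^2=0$, so $e_V=0$.

Secondly, for $e,e'\in H^2(B;\q)$ and $e''\in H^4(B;\q)$, comparing coefficients of the powers of $u$ shows that
\begin{equation}\label{eq:factor}
(u-e)(u^2+e'u+e'')=0\ \Longrightarrow\ e'=e,\quad e''=e^2,\quad e^3=c .
\end{equation}

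\begin{lem}\label{lem:ess}
There is an essential component of codimension $2$, and there is one of codimension $4$.
\end{lem}

\begin{proof}
Let $\omega_F$ be the weight of $\wt u$ on $F$. For $\omega,\omega'\in\f_p$ we apply \eqref{eq:loc} to the class
$$\wt\mu\,(\wt u-\omega t)(\wt u-\omega't).$$
The left hand side is $\int_X\mu u^2=1$. By Corollary \ref{cor:mu}, only components of codimension $2$ and $4$ contribute to the right hand side.

If $F$ has codimension $4$, then $\mu|_F$ has top degree and $\int_F\mu=k_F$. The contribution of $F$ is a multiple of $k_F(\omega_F-\omega)(\omega_F-\omega')$.

If $F$ has codimension $2$, then $e_G(F)=[F]|_F+\chi t$ with $\chi\ne0$. The contribution of $F$ is a linear combination of $\int_F\mu u=k_F$ and $\int_F\mu[F]=k_F^2$. It vanishes if $\omega=\omega'=\omega_F$, since then the class restricts to $\mu u^2|_F=0$.

So only essential components contribute. At most one of them has codimension $2$, because two such components would satisfy $\int_X\mu[F][F']=k_Fk_{F'}\ne0$ although they are disjoint. If there were no essential component of codimension $4$, we could therefore choose $\omega=\omega'$ to make the right hand side zero. This proves the second assertion.

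Suppose that no essential component has codimension $2$. Then at least three different weights occur on the essential components, since otherwise we could again make the right hand side zero. In particular $p\ge3$, so $X=M$.

For each essential $F$ the projection $F\to B$ has degree $k_F$, so it is injective on cohomology with coefficients in $\f_p$. But $\dim H^*(M;\f_p)=3\dim H^*(B;\f_p)$. By \eqref{eq:smith} these projections are isomorphisms with $\f_p$-coefficients, hence also with rational coefficients.

Thus $u|_F$ is the pull-back of a class $e_F\in H^2(B;\q)$, and so $(u-e_F)[F]=0$. By \eqref{eq:factor},
$$[F]=k_F(u^2+e_Fu+e_F^2),\qquad e_F^3=c .$$
If $F'$ is a second essential component, then $[F']$ restricts to zero on $F$. This gives
$$e_F^2+e_Fe_{F'}+e_{F'}^2=0\quad\text{in } H^4(B;\q).$$
By \eqref{eq:inU} the coefficient of $x_0^2$ on the left is $3$, a contradiction.
\end{proof}

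\subsection{The solution and its integrality}

\begin{prop}\label{prop:solution}
The system \eqref{eq:system} has an integral solution.
\end{prop}

\begin{proof}
Let $F$ and $F'$ be essential components of codimension $2$ and $4$. Put $k=k_F\neq0$ and write
$$[F]=k(u-e),\qquad e\in H^2(B;\q).$$
Since $F$ and $F'$ are disjoint, $[F][F']=0$. By \eqref{eq:factor} we have $e^3=c$, and by \eqref{eq:inU} the class $e$ lies in $U$. So $e$ is a rational solution of \eqref{eq:system}, and $ke$ is integral. It remains to show that $k=\pm1$.

We compute the signature of $F$ from \eqref{eq:index} and \eqref{eq:pont}. Polynomials in $u$ and $e$ are pulled back from the projectivization of $\xi$ over $C$, which is $10$-dimensional. So they vanish in degree $n$, and only the terms containing $s$ contribute. The part of degree $10$ of
$$\tanh\bigl(k(u-e)\bigr)\bigl(1+u^2+\tfrac65u^4+\cdots\bigr)$$
equals
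$$\tfrac65\,k\,u^4(u-e)-\tfrac13\,k^3u^2(u-e)^3+\tfrac2{15}\,k^5(u-e)^5 .$$
Integration along the fibre sends $u^4(u-e)$ to $c$, sends $u^2(u-e)^3$ to $c-e^3=0$, and sends $(u-e)^5$ to $c-10e^3=-9c$. Therefore
$$\sign(F)=\tfrac65(k-k^5)\,\lambda\int_Bs\,c=\tfrac{36}5(k-k^5)\,\lambda N\Lambda .$$
If $|k|\ge2$, then \eqref{eq:Lambda} gives $|\sign(F)|>3b+2$. But by \eqref{eq:smith},
$$|\sign(F)|\le\dim H^*(F;\f_p)\le\dim H^*(X;\f_p)\le3b+2 .$$
Hence $k=\pm1$, and $e$ is integral.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The decomposition of $M_a$ was given in \S\ref{sec:M}, and (1) is Proposition \ref{prop:circle}. If $M_a$ is symmetric, it has a diffeomorphism of prime order. By Proposition \ref{prop:trivial} this satisfies the assumptions of Section \ref{sec:var}. By Proposition \ref{prop:solution} and Lemma \ref{lem:cubic} we conclude that $a\in A$. This proves (2).
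\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:undec}]
For the manifold $M_a$ each of the four properties is equivalent to $a\in A$. Choose $A$ recursively enumerable but undecidable. Then the complement of $A$ is not recursively enumerable, which gives the last statement too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nielsen}]
Let $S=S^{n/2}\times S^{n/2}$, and let $\iota\colon S\to S$ be the product of two reflections. Let $R_\vartheta\in SO(n)$ be the rotation by $\vartheta$ in the first two coordinates. Choose a geodesic disk $D\subset S$ around a fixed point of $\iota$, with normal coordinates in which $\iota$ is $R_\pi$. Choose also a disk $D'$ in the interior of $M_+$. Write
$$X_a=(M_a-\mathring D')\cup (S^{n-1}\times[0,1])\cup(S-\mathring D).$$
Define $\varphi_a$ to be the identity on the first piece, $(x,\rho)\mapsto(R_{\pi\rho}x,\rho)$ on the neck, and $\iota$ on the last piece. Here and below the neck is reparametrized near its ends so that the maps are smooth.

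The map $\varphi_a$ acts by $-1$ on $H_{n/2}(S)$, so its mapping class is non-trivial. Its square is the twist of the neck by a loop generating $\pi_1SO(n)$. Rotating one factor of $S$ in a suitable plane gives a circle action which preserves $D$ and acts on it by such a loop. Running once through this action on $S-\mathring D$ undoes the twist, as in the treatment of the boundary diffeomorphism in \cite{KS}. So $[\varphi_a]$ has order two.

Let $a\in A$, and take the circle action of Proposition \ref{prop:circle}. By the disk theorem we may conjugate it so that it restricts to $R_\vartheta$ on $D'$. For $0\le\sigma\le1$ consider the diffeomorphism of $X_a$ given by the action of $e^{i\pi\sigma}$ on the first piece, by $R_{\pi(\sigma+(1-\sigma)\rho)}$ on the neck, and by $\iota$ on the last piece. This is an isotopy from $\varphi_a$ to an involution.

Conversely, an involution isotopic to $\varphi_a$ is non-trivial, preserves the orientation and acts trivially on $H^2(X_a;\z)$. Proposition \ref{prop:solution} applies with $p=2$, and so $a\in A$.
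\end{proof}

\end{document}
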